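\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Oh}{\mathcal{O}}

\title{Fluctuations of the number of zeros of the derivatives of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove, unconditionally, that the error terms in the zero counting formulas for $\zeta, \zeta', \zeta'', \dots$ satisfy a joint central limit theorem, with logarithmic correlations between nearby heights. The limit is non-degenerate: each derivative carries a fluctuation which is independent of those of the previous ones. For $\zeta'$, the variance is that of Selberg's theorem multiplied by $3 - \sqrt{2} \log (1 + \sqrt{2}) = 1.7535\ldots$ The excess comes from the winding of a Gaussian analytic function along a hyperbolic geodesic.
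\end{abstract}

\section{Introduction}

For $m \geq 0$, let $N_m(t)$ be the number of zeros of $\zeta^{(m)}$ with imaginary part in $(0,t]$, counted with multiplicity. For $m = 0$, we have
$$\Delta_0(t) := N_0(t) - \frac{t}{2\pi} \log \frac{t}{2 \pi e} = \frac{1}{\pi} \Im \log \zeta(1/2 + it) + \Oh(1),$$
and the statistics of this error term are well understood. If $U$ is uniform on $[0,1]$, Selberg's theorem \cite{Selberg} says that $\pi \Delta_0(UT)$ is asymptotically Gaussian with variance $\frac12 \log \log T$. The joint behavior at nearby heights has been described by Fujii \cite{Fujii} and Bourgade \cite{Bourgade}.

The Gaussian approximation also gives the size of the exponential moments
$$\nu_k(T) = \E [ \exp (2k \Im \log \zeta(1/2 + iUT))].$$
Under the Riemann hypothesis, Najnudel \cite{Naj} bounds them by $(\log T)^{k^2 + o(1)}$, Inoue \cite{Inoue} removes the $o(1)$, and Hughes \cite{Hughes} obtains the matching lower bound. (The last paper takes the hypothesis from a recently announced theorem of Alp\"oge, which we do not use.)

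The zeros of the derivatives are closely tied to those of $\zeta$. By Speiser's theorem, the Riemann hypothesis is equivalent to the absence of zeros of $\zeta'$ in the strip $0 < \Re s < 1/2$, and the quantitative version of this fact by Levinson and Montgomery \cite{LM} underlies Levinson's method. For $m \geq 1$, Berndt \cite{Berndt} has shown that
$$\Delta_m(t) := N_m(t) - \frac{t}{2\pi} \log \frac{t}{4 \pi e}$$
is $\Oh_m(\log t)$. Under the Riemann hypothesis, after work of Akatsuka \cite{Akatsuka}, this has been improved to $\Oh_m(\log t / \log \log t)$ by Ge \cite{Ge} for $m = 1$, and by Ge and Suriajaya \cite{GS} for all $m$. These bounds are the same as for $\Delta_0$. To our knowledge, the distribution of $\Delta_m$ has not been determined for any $m \geq 1$.

Hejhal \cite{Hejhal} has proven, under the Riemann hypothesis, that $\log |\zeta'|$ on the critical line has the same Gaussian fluctuations as $\log |\zeta|$. One could then expect $\Delta_m - \Delta_0$ to be negligible with respect to $\Delta_0$. We show that this is false for every $m \geq 1$.

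The reason is as follows. The difference $\Delta_m(t) - \Delta_0(t)$ counts the turns of $\zeta^{(m)}/\zeta$ around the origin along the horizontal line of height $t$. At distances between $1/\log T$ and $1$ to the right of the critical line, $\zeta'/\zeta$ behaves like a scale invariant Gaussian analytic function. Each dyadic range of distances then contributes a random winding of order one, and the number of these ranges is of order $\log \log T$.

Several ingredients have earlier counterparts. The Gaussian law of $\zeta'/\zeta$ at one point near the critical line is due to Guo \cite{Guo} and Lester \cite{Lester}, and Gaussian approximations of Euler products as random functions appear in Saksman and Webb \cite{SW}. The covariance of the angular velocity of a stationary Gaussian process goes back to Rice \cite{Rice}. The winding of such a process is studied by Le Doussal, Etzioni and Horovitz \cite{LEH}, and by Buckley and Feldheim \cite{BF}, who prove a central limit theorem. Here we need several windings at once, and for $m \geq 2$ the process which winds is not Gaussian, so we give full proofs.

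Our main result is the following.

\begin{theorem} \label{main}
There exists a symmetric array $(\sigma_{l,m})_{l,m \geq 0}$ with the following properties. Let $M, q \geq 1$, and let $h_1, \dots, h_q \in [0,1]$ depend on $T$ in such a way that the limits
$$c_{a,b} := \lim_{T \to \infty} \frac{- \log ( |h_a - h_b| + 1/\log T)}{\log \log T}$$
exist. Then, as $T \to \infty$, the vector
$$\left( \frac{\pi \Delta_m(UT + h_a)}{\sqrt{\frac12 \log \log T}} \right)_{1 \leq a \leq q, \; 0 \leq m \leq M}$$
converges in law to a centered Gaussian vector $(\mathcal{G}_{a,m})$ such that
$$\E [ \mathcal{G}_{a,l} \, \mathcal{G}_{b,m} ] = c_{a,b} \, \sigma_{l,m}.$$
The matrix $(\sigma_{l,m})_{0 \leq l,m \leq M}$ is positive definite for every $M$, and
$$\sigma_{0,0} = \sigma_{0,1} = 1, \qquad \sigma_{1,1} = 3 - \sqrt{2} \log (1 + \sqrt{2}).$$
\end{theorem}

No unproven hypothesis is needed. Let us mention three consequences. First, $\Delta_1 - \Delta_0$ is asymptotically independent of $\Delta_0$, and every non-trivial linear combination of the $\Delta_m$ has typical size $\sqrt{\log \log T}$. Second, for $0 \leq c < 1$, the number of zeros of $\zeta'$ with imaginary part in a random interval of length $(\log T)^{-c}$ is asymptotically Gaussian with variance $\sigma_{1,1} (1-c) \pi^{-2} \log \log T$. The zeros of $\zeta'$ are therefore less rigid than those of $\zeta$. Third, for $k = \lambda / \sqrt{\log \log T}$ with $\lambda$ fixed, Fatou's lemma gives
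$$\liminf_{T \to \infty} \E [ \exp( 2 k \pi \Delta_1(UT)) ] \geq e^{\sigma_{1,1} \lambda^2}.$$
Hence these exponential moments are not $\Oh((\log T)^{k^2})$ uniformly in $|k| \leq 1$.

The theorem only gives convergence in law. We do not determine the exponential moments of $\Delta_m$ for fixed $k$, and we make no progress on the conjectured asymptotic formula for $\nu_k(T)$. For $m \geq 2$, we obtain $\sigma_{m,m}$ as a convergent series of Gaussian expectations, for which we have no closed form.

The proof has three parts. In Section 2, we express the error terms as sums of windings over dyadic scales. In Section 3, we study these sums for a Gaussian analytic function. In Section 4, we couple $\zeta'/\zeta$ with this function, and we bound the contribution of the scales where the coupling fails.

\section{The error terms as sums of windings}

We fix $M \geq 1$. Implicit constants may depend on $M$ and $q$.

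By Spira \cite{Spira}, the derivatives of $\zeta$ have only real zeros far enough to the left. Using also their Dirichlet series, we can fix $B > 2$ such that the non-real zeros of $\zeta, \dots, \zeta^{(M)}$ satisfy $|\Re s - 1/2| < B$, and such that for $\Re s = 1/2 + B$ and $1 \leq m \leq M$,
\begin{equation} \label{right}
|\zeta(s) - 1| \leq 1/2, \qquad | 2^s (-\log 2)^{-m} \zeta^{(m)}(s) - 1 | \leq 1/2.
\end{equation}
For a meromorphic function $F$, we define
$$P_1 F = F, \qquad P_{m+1} F = (P_m F)' + F \, P_m F,$$
so that $P_m(\zeta'/\zeta) = \zeta^{(m)}/\zeta$. By induction, $P_m F$ is equal to $F^{(m-1)}$ plus a polynomial in the lower derivatives of $F$. Its coefficients are integers, the coefficient of $F^m$ is $1$, and it is homogeneous of weight $m$ if $F^{(\nu)}$ is given the weight $\nu + 1$.

By the functional equation and Stirling's formula, we have in any fixed vertical strip, for $t = \Im s$ large,
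\begin{equation} \label{FE}
\frac{\zeta'}{\zeta}(s) + \frac{\zeta'}{\zeta}(1-s) = - \log t + \Oh(1).
\end{equation}
By Cauchy's estimate, each derivative of the left-hand side is bounded.

We set $W_0 = \Delta_0$, and $W_m = \Delta_m - \Delta_0$ for $m \geq 1$.

\begin{proposition} \label{argument}
Let $t$ be large and different from the ordinates of the zeros of $\zeta, \dots, \zeta^{(M)}$. Up to $\Oh(1)$, the quantity $\pi W_0(t)$ is the change of $\arg \zeta$ along the segment from $1/2 + B + it$ to $1/2 + it$, and for $1 \leq m \leq M$, the quantity $2 \pi W_m(t)$ is the change of $\arg (\zeta^{(m)}/\zeta)$ along the segment from $1/2 + B + it$ to $1/2 - B + it$.
\end{proposition}

\begin{proof}
The first statement is Theorem 9.3 of Titchmarsh \cite{Tit}. For the second one, we apply the argument principle to $\zeta^{(m)}/\zeta$ on the rectangle $|\Re s - 1/2| \leq B$, $t_0 \leq \Im s \leq t$, where $t_0$ is a suitable large constant. The total change of argument is $2\pi (N_m(t) - N_0(t)) + \Oh(1)$. The lower side gives a constant, and the right side gives $- t \log 2 + \Oh(1)$ by \eqref{right}. On the left side, \eqref{FE} shows that $\zeta^{(m)}/\zeta = (- \log \Im s)^m (1 + o(1))$, so this side gives $\Oh(1)$. The main terms of $N_m$ and $N_0$ differ by $- t \log 2/ (2\pi)$, and the result follows.
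\end{proof}

We bound changes of argument by the classical method of Backlund (see Section 9.4 of \cite{Tit}), in the following form.

\begin{proposition} \label{Backlund}
Let $f$ be holomorphic on the closed disc of center $z_0$ and radius $R$, with $f(z_0) \neq 0$, and let $0 < \theta < 1$. On any subsegment of $[z_0 - \theta R, z_0 + \theta R]$ where $f$ does not vanish, the total variation of $\arg f$ is
$$\ll_\theta 1 + \log ( \sup |f| / |f(z_0)| ).$$
\end{proposition}

\begin{proof}
We can assume $z_0 = 0$ and $f(0) = 1$. For $|\varphi| < \pi/2$, the real points where $\arg f \equiv \pi/2 - \varphi$ modulo $\pi$ are zeros of $\frac12 (e^{i\varphi} f(z) + e^{-i\varphi} \overline{f(\bar z)})$. By Jensen's formula, at most $\log (\sup |f| / \cos \varphi) / \log (1/\theta)$ of them lie on the segment. The total variation is the integral of their number with respect to $\varphi$.
\end{proof}

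Let $\mathcal{D}$ and $\mathcal{D}'$ be the closed discs of center $3/2$ and radii $1$ and $5/4$. We denote by $\|F\|$ the supremum of $|F|$ on $\mathcal{D}$, which is infinite if $F$ has a pole there. We define
$$K(F) := 2 + \|F\| + \max_{1 \leq m \leq M} \, \max_{1 \leq x \leq 2} |P_m F(x)|^{-1},$$
and, when $K(F)$ is finite and $1 \leq m \leq M$,
$$w_0(F) := - \frac{1}{\pi} \Im \int_1^2 F(x) \, dx, \qquad w_m(F) := - \frac{1}{2\pi} \Im \int_1^2 \frac{(P_m F)'(x)}{P_m F(x)} \, dx.$$

\begin{proposition} \label{stable}
There exists $C \geq 1$, depending only on $M$, such that the following holds when $K(F)$ is finite and $0 \leq m \leq M$. We have
$$|w_m(F)| \ll \|F\| + \log K(F).$$
Moreover, if $\|F - F^*\| \leq K(F)^{-C}$, then $K(F^*) \leq 3 K(F)$ and
$$|w_m(F) - w_m(F^*)| \leq K(F)^C \|F - F^*\|.$$
\end{proposition}

\begin{proof}
The bounds on $w_0$ are clear. For $m \geq 1$, Cauchy's estimate gives $|P_m F| \ll K(F)^M$ on the disc of center $3/2$ and radius $3/4$, so the first bound follows from Proposition \ref{Backlund}. If $\|F - F^*\| \leq 1$, we similarly get, on $[1,2]$,
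$$| P_m F^* / P_m F - 1 | \ll K(F)^{M+1} \|F - F^*\|.$$
Since $K(F) \geq 2$, the other statements follow by taking $C$ large enough.
\end{proof}

For $h \in \mathbb{R}$ and $j \in \mathbb{Z}$, we write
$$F_{h,j}(z) := 2^{-j} F(ih + 2^{-j} z), \qquad D(z) := \frac{\zeta'}{\zeta}(1/2 + iUT + z).$$
By homogeneity, $P_m(F_{h,j})(z) = 2^{-jm} (P_m F)(ih + 2^{-j} z)$. Hence $w_m(D_{h,j})$ is the contribution of the range $2^{-j} \leq \Re s - 1/2 \leq 2^{1-j}$ to the expression of $W_m(UT + h)$ given in Proposition \ref{argument}. From now on, we set
$$n := \lfloor \log \log T / \log 2 \rfloor, \qquad J := \lfloor n^{1/5} \rfloor.$$
We will see that only the indices $J \leq j \leq n - J$ matter.

\section{Windings of a Gaussian analytic function}

Let $G$ be the centered complex Gaussian analytic function on $\Re z > 0$ with
$$\E [ G(z) \overline{G(z')} ] = (z + \overline{z'})^{-2}, \qquad \E[G(z) G(z')] = 0.$$
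Each $G_{h,j}$ has the law of $G$, and so have $-G$ and $z \mapsto \overline{G(\bar z)}$. We use two representations of this law. The first one is
\begin{equation} \label{series}
G = \sum_{\nu \geq 0} g_\nu \phi_\nu, \qquad \phi_\nu(z) = 2 \sqrt{\nu + 1} \, \frac{(z-1)^\nu}{(z+1)^{\nu+2}},
\end{equation}
where the $g_\nu$ are independent standard complex Gaussian variables. The second one is
\begin{equation} \label{noise}
G(z) = \frac{1}{\sqrt{\pi}} \int_{\Re v > 0} \frac{d\mathcal{W}(v)}{(z + \bar v)^2},
\end{equation}
where $\mathcal{W}$ is a complex white noise. It follows from the reproducing property of the Bergman kernel $\pi^{-1} (z + \bar v)^{-2}$.

\begin{proposition} \label{tails}
For $V \geq 1$, we have $\Prob[K(G) > V] \ll V^{-1/2}$. The variables $\|G\|$ and $w_m(G)$ have finite moments of all orders, and $w_m(G)$ is centered. Moreover, there exists $c > 0$, depending only on $M$, such that if $F$ and $F^*$ both have the law of $G$ and $\E \|F - F^*\| \leq \varepsilon$, then
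\begin{equation} \label{L2}
\E [ |w_m(F) - w_m(F^*)|^2 ] \ll \varepsilon^{c}.
\end{equation}
\end{proposition}

\begin{proof}
Cauchy's formula on the boundary of $\mathcal{D}'$ shows that $\|G\|$ has all its moments finite. The span of the $\phi_\nu$ consists of the polynomials in the local coordinate $(z-1)/(z+1)$, multiplied by a non-vanishing function. Hence the Gaussian vector $(G(x), \dots, G^{(M-1)}(x))$ is non-degenerate, uniformly in $x \in [1,2]$ by continuity. Conditioning on the derivatives of order less than $m-1$, we get
$$\Prob [ |P_m G(x)| \leq 2/V ] \ll V^{-2}.$$
Outside an event of probability $\Oh(V^{-1/2})$, we have $\|G\| \leq V$ and $|(P_m G)'| \leq V^{1/2}$ on $[1,2]$. In this case, if $|P_m G| \leq 1/V$ somewhere on $[1,2]$, then $|P_m G| \leq 2/V$ at some point of a fixed grid of $\Oh(V^{3/2})$ points. This gives the tail bound on $K(G)$.

The moments of $w_m(G)$ are then finite by Proposition \ref{stable}. Replacing $G(z)$ by $\overline{G(\bar z)}$ changes the sign of $w_m(G)$, so this variable is centered.

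For \eqref{L2}, we can assume $\varepsilon < 1$. Outside an event of probability $\Oh(\varepsilon^{1/(8C)})$, we have $K(F) \leq \varepsilon^{-1/(4C)}$ and $\|F - F^*\| \leq \varepsilon^{1/2}$, and then $|w_m(F) - w_m(F^*)| \leq \varepsilon^{1/4}$. On the exceptional event, we use the Cauchy-Schwarz inequality and the fourth moments.
\end{proof}

We deduce a central limit theorem for the Gaussian model.

\begin{proposition} \label{GaussCLT}
The terms of the series
$$\Gamma_{l,m} := \frac{1}{\log 2} \sum_{d \in \mathbb{Z}} \E [ w_l(G) \, w_m(G_{0,d}) ]$$
decay exponentially in $|d|$. For $h_1, \dots, h_q$ as in Theorem \ref{main}, the variables
$$\frac{1}{\sqrt{\log \log T}} \sum_{j = J}^{n-J} w_m(G_{h_a,j}), \qquad 1 \leq a \leq q, \; 0 \leq m \leq M,$$
converge jointly in law to centered Gaussian variables with covariances $c_{a,b} \Gamma_{l,m}$.
\end{proposition}

\begin{proof}
We use \eqref{noise}. For an integer $R \geq 1$, let
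$$Q_R := \{ v : \, 2^{-R} < \Re v < 2^R, \; |\Im v| < 2^R \},$$
and let $G^*$ be obtained by resampling the noise outside $Q_R$. For $z \in \mathcal{D}'$, the quantity $\E[|G(z) - G^*(z)|^2]$ is dominated by the integral of $(1 + |v|)^{-4}$ on the rest of the half-plane, which is $\Oh(2^{-R})$. Hence $\E \|G - G^*\| \ll 2^{-R/2}$.

Let $w_m^R(h,j)$ be the conditional expectation of $w_m(G_{h,j})$ given the noise in the box $ih + 2^{-j} Q_R$. By \eqref{L2} and by invariance, there exists $c' > 0$ such that
\begin{equation} \label{local}
\| w_m(G_{h,j}) - w_m^R(h,j) \|_{L^2} \ll 2^{-c'R}.
\end{equation}
Two boxes whose indices $j$ differ by at least $2R$ are disjoint. Therefore, uniformly in $a$, $b$ and $j$,
\begin{equation} \label{cov}
\E [ w_l(G_{h_a,j}) \, w_m(G_{h_b,j+d}) ] \ll 2^{-c'|d|/2}.
\end{equation}

Let us fix $d$ and $\varepsilon > 0$. If $j < (c_{a,b} - \varepsilon) n$, then $2^j |h_a - h_b| \to 0$ uniformly, so $\E \|G_{h_a,j+d} - G_{h_b,j+d}\| \to 0$. By \eqref{L2}, the left-hand side of \eqref{cov} then tends to $\E[w_l(G) w_m(G_{0,d})]$. If $(c_{a,b} + \varepsilon) n < j \leq n$, then $2^j |h_a - h_b| \to \infty$ uniformly. For each $R$, the two boxes are then eventually disjoint, so the left-hand side of \eqref{cov} tends to zero. By dominated convergence, the covariances of the variables in the statement converge to $c_{a,b} \Gamma_{l,m}$.

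It remains to prove that a fixed linear combination of them is asymptotically Gaussian. Up to a convergent factor, it has the form $n^{-1/2} \sum_j Y_j$. Let $Y_j^R$ be obtained from $Y_j$ by replacing each $w_m(G_{h_a,j})$ by $w_m^R(h_a,j)$. By \eqref{local}, applied to $R$ and, if $|d| \geq 2R$, to $\lfloor |d|/2 \rfloor$, the variance of $n^{-1/2} \sum_j (Y_j - Y_j^R)$ is
$$\ll \sum_{d \in \mathbb{Z}} \min (2^{-c'R}, 2^{-c'|d|/2}),$$
which tends to zero as $R \to \infty$, uniformly in $T$.

For fixed $R$, the sequence $(Y_j^R)_j$ is centered and $2R$-dependent, with bounded fourth moments. We split it into blocks of length $\lfloor \sqrt{n} \rfloor$ separated by $2R$ terms, and we apply Lyapunov's theorem to the blocks. This shows that the characteristic function of $n^{-1/2} \sum_j Y_j^R$ differs by $o(1)$ from that of a centered Gaussian variable with the same variance. Letting $R \to \infty$ completes the proof.
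\end{proof}

The first entries of $\Gamma$ can be computed.

\begin{proposition} \label{explicit}
We have
$$2 \pi^2 \Gamma_{0,0} = 1, \qquad \Gamma_{0,1} = 0, \qquad 2 \pi^2 \Gamma_{1,1} = 2 - \sqrt{2} \log (1 + \sqrt{2}).$$
\end{proposition}

\begin{proof}
Replacing $G$ by $-G$ changes the sign of $w_0$ and preserves $w_1$, so $\Gamma_{0,1} = 0$. The process $X(u) = 2 e^u G(e^u)$ is stationary, with covariance $r(u) = \cosh^{-2}(u/2)$. Since $G(x) dx = X(u) du/2$ for $x = e^u$, we get
$$\Gamma_{0,0} = \frac{1}{8 \pi^2} \int_{-\infty}^{\infty} r(u) \, du = \frac{1}{2\pi^2}.$$
Let $\omega = \Im (X'/X)$. By Propositions \ref{Backlund} and \ref{tails}, the integral of $|\omega|$ on a bounded interval is in $L^2$. Fubini's theorem then gives
\begin{equation} \label{Fubini}
4 \pi^2 \Gamma_{1,1} = \lim_{L \to \infty} 2 \int_0^L (1 - u/L) \, \E[\omega(0) \omega(u)] \, du,
\end{equation}
where $L$ runs through the multiples of $\log 2$.

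We now rederive Rice's formula for the last expectation. We fix $u > 0$, we write $X_1 = X(0)$, $X_2 = X(u)$, and we evaluate $r, r', r''$ at $u$. Gaussian regression gives, with $\alpha = - r'/(1 - r^2)$,
$$X'(0) = \alpha (X_2 - r X_1) + Z_1, \qquad X'(u) = - \alpha (X_1 - r X_2) + Z_2,$$
where $(Z_1, Z_2)$ is independent of $(X_1, X_2)$ and
$$\kappa := \E[Z_1 \overline{Z_2}] = - r'' - \frac{r \, r'^2}{1 - r^2}.$$
If $\varphi$ is the argument of $X_2/X_1$, we deduce
$$\E[\omega(0) \omega(u)] = \alpha^2 \, \E[\sin^2 \varphi] + \frac{\kappa}{2} \, \Re \, \E [ (\overline{X_1} X_2)^{-1} ].$$
Given $X_1$, the variable $X_2$ is complex Gaussian with mean $\mu = r X_1$ and variance $v = 1 - r^2$. We have
$$\E [ X_2^{-1} \, | \, X_1 ] = \frac{1 - e^{-|\mu|^2/v}}{\mu}, \qquad \E [ \overline{X_2}/X_2 \, | \, X_1 ] = \frac{\bar\mu}{\mu} \left( 1 - \frac{1 - e^{-|\mu|^2/v}}{|\mu|^2/v} \right).$$
The first formula is obtained by averaging on the circles of center $\mu$, and the second one by applying $\bar\mu + v \, \partial/\partial \mu$ to the first one. Now $|X_1|^2$ is a standard exponential variable. With $\ell = - \log (1 - r^2)$, Frullani's integral gives
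$$\E [ (\overline{X_1} X_2)^{-1} ] = \frac{\ell}{r}, \qquad \E [\sin^2 \varphi] = \frac{(1 - r^2) \ell}{2 r^2},$$
and therefore
$$\E[\omega(0) \omega(u)] = \frac{r'^2 - r r''}{2 r^2} \, \ell = - \frac12 (\log r)'' \, \ell.$$
For $y = \tanh(u/2)$, we have $(\log r)' = - y$ and $1 - r^2 = y^2 (2 - y^2)$. In particular, the integrand in \eqref{Fubini} is nonnegative, and
$$4 \pi^2 \Gamma_{1,1} = - \int_0^1 \log ( y^2 (2 - y^2)) \, dy = 4 - 2 \sqrt{2} \log (1 + \sqrt{2}). \qedhere$$
\end{proof}

For higher derivatives, we prove non-degeneracy by moving one zero of $P_M G$ across the real axis, without changing the other windings.

\begin{proposition} \label{positive}
The matrix $(\Gamma_{l,m})_{0 \leq l,m \leq M}$ is positive definite.
\end{proposition}

\begin{proof}
Suppose that $\sum_{l,m} \lambda_l \lambda_m \Gamma_{l,m} = 0$ for a non-zero real vector $\lambda$. Since $\Gamma_{0,0} > 0$, we can assume, after decreasing $M$, that $M \geq 1$ and $\lambda_M \neq 0$. Let $w = \sum_m \lambda_m w_m$. The covariances decay exponentially, so the sums $\sum_{0 \leq j < N} w(G_{0,j})$ are bounded in $L^2$. If $\psi(G)$ is a weak limit point of their Ces\`aro means, then $w(G) = \psi(G) - \psi(G_{0,1})$ almost surely. Hence
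$$\sum_{j=-N}^{N-1} w(G_{0,j}) = \psi(G_{0,-N}) - \psi(G_{0,N}).$$

For $\tau \in \mathbb{C}$, let $G^\tau$ be obtained from \eqref{series} by replacing $g_{M-1}$ by $\tau$. On each compact subset of the half-plane,
\begin{equation} \label{far}
G^\tau_{0,j} - G^{\tau'}_{0,j} = \Oh ( |\tau - \tau'| \, 2^{-|j|}).
\end{equation}
By the Borel-Cantelli lemma, we almost surely have $K(G_{0,j}) \leq j^4$ for large $|j|$. By Proposition \ref{stable}, for $\tau, \tau'$ in any given bounded set, the terms of
$$\Sigma(\tau, \tau') := \sum_{j \in \mathbb{Z}} \big( w(G^\tau_{0,j}) - w(G^{\tau'}_{0,j}) \big)$$
with $|j|$ large enough are then well defined, and they are $\Oh(|\tau - \tau'| 2^{-|j|/2})$.

If $\tau$ and $\tau'$ are independent standard complex Gaussian variables, independent of $G$, then $G^\tau$ and $G^{\tau'}$ have the law of $G$. Approximating $\psi$ in $L^2$ by bounded Lipschitz functions of finitely many values of $G$, we deduce from \eqref{far} that $\psi(G^\tau_{0,\pm N}) - \psi(G^{\tau'}_{0,\pm N}) \to 0$ in $L^2$. Hence, almost surely,
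\begin{equation} \label{vanish}
\Sigma(\tau, \tau') = 0 \quad \text{for Lebesgue almost every } (\tau, \tau').
\end{equation}

The function $\phi_\nu$ vanishes at $1$ with exact order $\nu$. Hence $P_M G^\tau(1)$ is a non-constant affine function of $\tau$, whose root $\tau_0$ depends only on the $g_\nu$ with $\nu \leq M-2$. The following properties hold almost surely.
\begin{itemize}
\item For $1 \leq m < M$, we have $P_m G^{\tau_0}(1) = P_m G(1) \neq 0$.
\item We have $(P_M G^{\tau_0})'(1) \neq 0$, since this is a non-constant affine function of $g_M$.
\item For $1 \leq m \leq M$, the function $P_m G^{\tau_0}$ has no zero on $(0, \infty) \setminus \{1\}$. Indeed, let us condition on the $g_\nu$ with $\nu \leq M-2$. At any $x \neq 1$, the derivatives of order less than $M$ of $\sum_{\nu \geq M} g_\nu \phi_\nu$ form a non-degenerate Gaussian vector, because $\phi_M(x) \neq 0$. The grid argument of Proposition \ref{tails} then applies on each compact interval which avoids $1$.
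\end{itemize}
For $\tau$ close to $\tau_0$, the function $P_M G^\tau$ thus has one simple zero $z(\tau)$ close to $1$, and $z'(\tau_0) \neq 0$. The two open sets where $\Im z(\tau)$ is positive and negative both accumulate at $\tau_0$.

Let $\tau$ and $\tau'$ tend to $\tau_0$, one in each set. On a compact interval containing $1$ in its interior, the changes of $\arg (x - z(\tau))$ and of $\arg (x - z(\tau'))$ differ by $\pm 2\pi + o(1)$. The functions $P_M G^\tau(x)/(x - z(\tau))$ and $P_m G^\tau(x)$, $m < M$, converge uniformly on this interval to functions without zeros. The contributions of $w_0$ and of the large values of $|j|$ to $\Sigma(\tau, \tau')$ tend to zero. Therefore $\Sigma(\tau, \tau') \to \pm \lambda_M$, which contradicts \eqref{vanish}.
\end{proof}

\section{Comparison of $\zeta'/\zeta$ with the Gaussian function and proof of the main theorem}

We denote the non-trivial zeros of $\zeta$ by $\rho = \beta + i\gamma$, and we use two unconditional results of Selberg. The first one (Theorem 9.19(C) of \cite{Tit}) is the density estimate
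\begin{equation} \label{density}
\# \{ \rho : \, \beta > 1/2 + v, \; |\gamma| \leq 2T \} \ll T^{1 - v/4} \log T,
\end{equation}
uniformly in $v \geq 0$. The second one (Theorem 14.20 of \cite{Tit}) is an explicit formula. For $x \geq 2$, let $\Lambda_x(k) = \Lambda(k)$ if $k \leq x$, and $\Lambda_x(k) = \Lambda(k) \log (x^2/k)/\log x$ if $x < k \leq x^2$. After bounding the terms coming from the pole and from the trivial zeros, the formula reads, for $\Re s \geq 1/2$, $\Im s \geq x$ and $\zeta(s) \neq 0$,
\begin{equation} \label{explicitformula}
\frac{\zeta'}{\zeta}(s) = - \sum_{k \leq x^2} \frac{\Lambda_x(k)}{k^s} + \frac{1}{\log x} \sum_\rho \frac{x^{\rho - s} - x^{2(\rho - s)}}{(s - \rho)^2} + \Oh \left( \frac{1}{\Im s} \right).
\end{equation}
We also note that $N_0(T) \ll T \log T$ gives, by termwise integration,
\begin{equation} \label{Poisson}
\E \left[ \sum_\rho \frac{\delta}{\delta^2 + (\gamma - UT - h)^2} \right] \ll \log T
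\end{equation}
for $0 < \delta \leq 1$ and $0 \leq h \leq 1$.

The following coupling will be applied once to all the central scales together, and then separately to each of the other scales.

\begin{proposition} \label{coupling}
Let $A > 0$, let $r \geq 1$ be an integer, and let $\mathcal{I}$ be a non-empty set of at most $r^6$ pairs $(h,j)$ such that $0 \leq h \leq 1$ and $r \leq j \leq n - r$. Then $U$ and $G$ can be defined on the same probability space in such a way that
$$\Prob \Big[ \max_{(h,j) \in \mathcal{I}} \| D_{h,j} - G_{h,j} \| > r^{-A} \Big] \ll_A r^{-A}.$$
\end{proposition}

\begin{proof}
We can assume that $r$ is large in terms of $A$. We call a quantity negligible if it decays faster than any power of $r$. Since $\log T \geq 2^{2r}$, this is the case of $T^{-1/2}$. We define $x$ and $y$ by
$$\log x = 2^{-r/2} \log T, \qquad \log y = 2^{r/2}.$$
For $(h,j) \in \mathcal{I}$, we write $\delta = 2^{-j}$ and $t = UT + h$. We have $2^r/\log T \leq \delta \leq 2^{-r}$, and we can discard the event $t \leq \sqrt{T}$.

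\emph{Reduction to a sum on primes.} We multiply \eqref{explicitformula} by $\delta$, for $s = 1/2 + it + \delta z$ and $z \in \mathcal{D}$. If $\beta \leq 1/2 + \delta/4$, then $|x^{\rho - s}| \leq x^{-\delta/4}$ and
\begin{equation} \label{distance}
|s - \rho|^2 \gg \delta^2 + (\gamma - t)^2.
\end{equation}
By \eqref{Poisson}, the supremum in $z$ of the contribution of these zeros has expectation $\Oh(2^{r/2} x^{-\delta/4})$, which is negligible.

By \eqref{density}, the probability that some zero satisfies $\beta > 1/2 + \delta/4$ and $|\gamma - t| \leq 2\delta$ is $\Oh(\delta T^{-\delta/16} \log T)$, which is also negligible. Outside this event, \eqref{distance} holds for all the zeros. Since $x^2 \leq T^{1/8}$, partial summation and \eqref{density} bound the expected supremum of the contribution of the remaining zeros by a constant times
$$\frac{1}{T \log x} \sum_{\beta > 1/2 + \delta/4, \, |\gamma| \leq 2T} T^{(\beta - 1/2)/8} + \frac{x \log T}{T} \ll 2^{r/2} T^{-\delta/32} + T^{-1/2}.$$

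In the sum on $k$, consider the primes up to $y$ and the higher powers of primes. By the mean value theorem for Dirichlet polynomials, their contribution has mean square $\Oh(\delta^2 \log^2 y) = \Oh(2^{-r})$ at each point of $\mathcal{D}'$. By Cauchy's formula, the same bound holds for its supremum on $\mathcal{D}$. Hence, outside an event of negligible probability, $\|D_{h,j} - H_{h,j}\|$ is negligible for all $(h,j) \in \mathcal{I}$, where
$$H(z) := - \sum_{y < p \leq x^2} \frac{\Lambda_x(p)}{p^{1/2 + z}} \, p^{-iUT}.$$

\emph{Comparison of the covariances.} Let $\widetilde{H}$ be obtained from $H$ by replacing the $p^{-iUT}$ by independent standard complex Gaussian variables. Take two pairs $(h,j), (h',j') \in \mathcal{I}$ and $z, z' \in \mathcal{D}'$, and set $\delta' = 2^{-j'}$, $v = \delta z + \delta' \overline{z'} + i(h - h')$. Then
$$\E \Big[ \widetilde{H}_{h,j}(z) \overline{\widetilde{H}_{h',j'}(z')} \Big] = \delta \delta' \sum_{y < p \leq x^2} \frac{\Lambda_x(p)^2}{p^{1+v}},$$
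whereas the same covariance for $G$ is $\delta \delta' v^{-2}$. Comparing with $(\zeta'/\zeta)'(1+v)$, we have $\sum_p p^{-1-v} \log^2 p = v^{-2} + \Oh(1)$ for $\Re v > 0$, $|v| \leq 2$. After multiplication by $\delta \delta'$, the primes up to $y$ contribute $\Oh(2^{-r})$ to this sum. Since $\Re v \geq (\delta + \delta')/4$, the sum of the absolute values of the terms with $p > x$ contributes
$$\ll \delta \delta' (\delta + \delta')^{-2} x^{-(\delta + \delta')/8} \ll 2^{-r}.$$
The two covariances then differ by $\Oh(2^{-r})$.

In particular, $G_{h,j}$, $\widetilde{H}_{h,j}$ and, by the mean value theorem, $H_{h,j}$ have bounded mean square on $\mathcal{D}'$. Their Taylor coefficients of order $\nu$ at $3/2$ have $L^2$ norm $\Oh((4/5)^\nu)$, so the orders $\nu \geq r$ are negligible on $\mathcal{D}$. Let $V_G$, $V_{\widetilde{H}}$ and $V_H$ be the vectors formed by the real and imaginary parts of the coefficients of order $\nu < r$, for all the pairs in $\mathcal{I}$. Their dimension is $d \leq 2 r^7$.

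The Powers-St\o rmer inequality \cite{PS} states that $\|S^{1/2} - S'^{1/2}\|_{HS}^2$ is at most the trace norm of $S - S'$, for positive semidefinite matrices $S, S'$. Writing $V_G$ and $V_{\widetilde{H}}$ as images of the same standard Gaussian vector, we then get a coupling such that $\E[|V_G - V_{\widetilde{H}}|^2] \ll d^2 2^{-r}$.

\emph{Comparison of the laws.} It remains to couple $V_H$ and $V_{\widetilde{H}}$. Let $\varepsilon = r^{-2A-10}$, and let $\theta \in \mathbb{R}^d$ satisfy $|\theta| \leq r^4/\varepsilon$. We have $\theta \cdot V_H = \Re \sum_p a_p p^{-iUT}$, where
$$\sum_p |a_p|^2 \leq r^{\Oh_A(1)}, \qquad \max_p |a_p|^2 \leq r^{\Oh_A(1)} y^{-1/2}, \qquad \sum_p |a_p| \leq x^2.$$
Let $R = 2 \lfloor 2^{r/3} \rfloor$, so that $x^{2R} \leq T^{1/4}$. A power of $\theta \cdot V_H$ of order at most $R$ is a combination of terms $(k/k')^{iUT}$ with $k, k' \leq T^{1/4}$, and the absolute values of its coefficients sum to at most $T^{1/4}$. A term with $k \neq k'$ has expectation $\Oh(T^{-3/4})$. Up to $\Oh(T^{-1/2})$, these moments are then unchanged if we replace the $p^{-iUT}$ by independent uniform variables on the unit circle.

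For independent variables, the moment of order $R$ is at most $(R \sum_p |a_p|^2)^{R/2} \leq e^{-R} R!$. Moreover, the characteristic function is a product of Bessel functions, equal to $\exp ( - \sum_p |a_p|^2/4) + \Oh(\sum_p |a_p|^4)$. Taylor's formula now gives
$$\E [ e^{i \theta \cdot V_H} ] - \E [ e^{i \theta \cdot V_{\widetilde{H}}} ] \ll \exp ( - 2^{r/4}).$$

Let us add to each of the two vectors an independent centered Gaussian vector with covariance $\varepsilon^2 I_d$. By Fourier inversion, the two resulting densities differ everywhere by
$$\ll (2 r^4/\varepsilon)^d \exp(-2^{r/4}) + \varepsilon^{-d} e^{-r^8/4} \ll e^{-r^8/5}.$$
The cube $[-1/\varepsilon, 1/\varepsilon]^d$ has volume $\exp(\Oh_A(r^7 \log r))$, and its complement has mass $\Oh(d \varepsilon^2)$ for both laws. Hence the perturbed vectors can be made equal outside an event of probability $\Oh(d \varepsilon^2)$. The perturbations have expected $\ell^1$ norm at most $d \varepsilon \leq 2 r^{-2A-3}$. Gluing the couplings and applying Markov's inequality completes the proof.
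\end{proof}

The coupling says nothing within distance $\Oh(1/\log T)$ of the critical line. There, we use the functional equation, which gives a point just to the left of the line where $\zeta^{(m)}/\zeta$ is large.

\begin{proposition} \label{ends}
Let $h \in [0,1]$ depend on $T$, and let $0 \leq m \leq M$. Then, in probability,
$$\frac{1}{\sqrt{n}} \Big( W_m(UT + h) - \sum_{j=J}^{n-J} w_m(D_{h,j}) \Big) \underset{T \to \infty}{\longrightarrow} 0.$$
\end{proposition}

\begin{proof}
Let $t = UT + h$. We can assume that $t \geq T/\log T$ and that Proposition \ref{argument} applies. We fix a large integer $j_0$, and we set $\delta = 2^{-j_0}$, $\eta = 2^{j_0 - n}$. We write $\Oh_P(1)$ for a quantity which is bounded in probability as $T \to \infty$, for fixed $j_0$. We split the horizontal segment according to the value of $v = \Re s - 1/2$.

\emph{The range $\eta \leq v \leq 2\delta$.} For $j_0 \leq j \leq n - j_0$, we apply Proposition \ref{coupling} to the single pair $(h,j)$, with $r = \min(j, n-j)$ and $A = 4C$. By Propositions \ref{stable} and \ref{tails}, we have
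\begin{equation} \label{good}
\|D_{h,j}\| \leq 2r, \qquad K(D_{h,j}) \leq 3 r^4
\end{equation}
with probability $1 - \Oh(r^{-2})$. After discarding an event of probability $\Oh(1/j_0)$, we can assume \eqref{good} for all these $j$. Then $w_m(D_{h,j}) \ll r$, and the indices outside $[J, n-J]$ contribute $\Oh(J^2) = o(\sqrt{n})$.

\emph{The range $2 \delta \leq v \leq B$.} Consider the disc of center $1/2 + B + it$ and radius $B - \delta$. The mean square of $\zeta$ is bounded on the lines $\Re s \geq 1/2 + \delta/2$, away from the pole (Section 7.2 of \cite{Tit}). By subharmonicity, the supremum of $|\zeta|$ on the disc is $\Oh_P(1)$. By Cauchy's estimate, \eqref{right} and Proposition \ref{Backlund}, the changes of argument of $\zeta, \dots, \zeta^{(M)}$ on this range are $\Oh_P(1)$.

Moreover, by \eqref{density}, the disc contains no zero of $\zeta$ with probability $1 - o(1)$. The Borel-Carath\'eodory theorem then shows that each derivative of $\log \zeta$ is $\Oh_P(1)$, uniformly on this range.

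\emph{The range $-B \leq v \leq -\eta$.} Let $0 \leq \nu < M$ and $j_0 \leq j \leq n - j_0$. For $2^{-j} \leq |v| \leq 2^{1-j}$, Cauchy's estimate and \eqref{good} give
$$(\zeta'/\zeta)^{(\nu)}(1/2 + |v| + it) \ll (n-j) 2^{j(\nu+1)} \ll j_0 2^{-j_0} (\log T)^{\nu+1}.$$
For $2\delta \leq |v| \leq B$, the left-hand side is $\Oh_P(1)$ by the previous step. Now $1 - s$ is the conjugate of $1/2 + |v| + it$. From \eqref{FE} and the homogeneity of $P_m$, we deduce that if $j_0$ is large enough, then with probability $1 - o(1)$ on the event which we have kept,
\begin{equation} \label{left}
\left| (- \log T)^{-l} \, \frac{\zeta^{(l)}(s)}{\zeta(s)} - 1 \right| \leq \frac12
\end{equation}
on the whole range, for $1 \leq l \leq M$. The changes of argument of these quotients are then at most $\pi$.

\emph{The range $|v| \leq \eta$.} Let $s_0 = 1/2 - \eta + it$. Since $D_{h,n-j_0}$ has no pole in $\mathcal{D}$, and since the zeros are symmetric with respect to the critical line, there is no zero within distance $\eta/2$ of $s_0$. Hence $|s_0 - \rho|^2 \gg \eta^2 + (\gamma - t)^2$ for all $\rho$. We write the Hadamard product of $(s-1)\zeta(s)$ centered at $s_0$, and we use the inequality $|(1+z) e^{-z}| \leq e^{|z|^2/2}$. This gives
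$$\log \sup_{|s - s_0| \leq 4\eta} \left| \frac{\zeta(s)}{\zeta(s_0)} \right| \ll 1 + \eta \left| \frac{\zeta'}{\zeta}(s_0) \right| + \sum_\rho \frac{\eta^2}{\eta^2 + (\gamma - t)^2}.$$
We have $1 \leq \eta \log T \leq 2^{j_0 + 1}$, so the right-hand side is $\Oh_P(1)$ by \eqref{Poisson} and \eqref{left}. By Cauchy's estimate and \eqref{left}, for $0 \leq l \leq M$,
$$\sup_{|s - s_0| \leq 3\eta} |\zeta^{(l)}(s)| \leq \Oh_P(1) \, (\log T)^l |\zeta(s_0)| \leq \Oh_P(1) \, |\zeta^{(l)}(s_0)|.$$
By Proposition \ref{Backlund}, the total variation of $\arg \zeta^{(l)}$ on this range is $\Oh_P(1)$.

Altogether, outside an event of probability $\Oh(1/j_0) + o(1)$, the difference in the statement is $\Oh(J^2) + \Oh_P(1)$ before division by $\sqrt{n}$. We conclude by letting $T \to \infty$, and then $j_0 \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We apply Proposition \ref{coupling}, with $r = J$ and $A = 15 C + 10$, to the pairs $(h_a, j)$ such that $1 \leq a \leq q$ and $J \leq j \leq n - J$. Their number is at most $qn \leq J^6$ for large $T$. By Proposition \ref{tails}, we have $K(G_{h_a,j}) \leq n^3$ for all these pairs, with probability $1 - o(1)$. Proposition \ref{stable} then gives, with probability $1 - o(1)$,
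$$\sum_{j=J}^{n-J} | w_m(D_{h_a,j}) - w_m(G_{h_a,j}) | \leq n^{3C+1} J^{-A} = o(1).$$
By Propositions \ref{ends} and \ref{GaussCLT}, the variables $W_m(UT + h_a)/\sqrt{\log \log T}$ converge jointly to centered Gaussian variables with covariances $c_{a,b} \Gamma_{l,m}$.

We have $\Delta_0 = W_0$ and $\Delta_m = W_0 + W_m$ for $m \geq 1$. This gives the convergence stated in the theorem, with $\sigma_{0,0} = 2\pi^2 \Gamma_{0,0}$ and, for $l, m \geq 1$,
$$\sigma_{0,m} = 2\pi^2 (\Gamma_{0,0} + \Gamma_{0,m}), \qquad \sigma_{l,m} = 2 \pi^2 (\Gamma_{0,0} + \Gamma_{0,l} + \Gamma_{0,m} + \Gamma_{l,m}).$$
The linear map from $(W_m)$ to $(\Delta_m)$ is invertible, so the matrix $\sigma$ is positive definite by Proposition \ref{positive}. The explicit values follow from Proposition \ref{explicit}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Akatsuka}
H.~Akatsuka.
\newblock Conditional estimates for error terms related to the distribution of zeros of $\zeta'(s)$.
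\newblock {\em J. Number Theory}, 132:2242--2257, 2012.

\bibitem{Berndt}
B.~C. Berndt.
\newblock The number of zeros for $\zeta^{(k)}(s)$.
\newblock {\em J. London Math. Soc. (2)}, 2:577--580, 1970.

\bibitem{Bourgade}
P.~Bourgade.
\newblock Mesoscopic fluctuations of the zeta zeros.
\newblock {\em Probab. Theory Relat. Fields}, 148:479--500, 2010.

\bibitem{BF}
J.~Buckley and N.~Feldheim.
\newblock The winding of stationary Gaussian processes.
\newblock {\em Probab. Theory Relat. Fields}, 172:583--614, 2018.

\bibitem{Fujii}
A.~Fujii.
\newblock On the zeros of Dirichlet $L$-functions. I.
\newblock {\em Trans. Amer. Math. Soc.}, 196:225--235, 1974.

\bibitem{Ge}
F.~Ge.
\newblock The number of zeros of $\zeta'(s)$.
\newblock {\em Int. Math. Res. Not.}, (5):1578--1588, 2017.

\bibitem{GS}
F.~Ge and A.~I. Suriajaya.
\newblock Note on the number of zeros of $\zeta^{(k)}(s)$.
\newblock {\em Ramanujan J.}, 55:661--672, 2021.

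\bibitem{Guo}
C.~R. Guo.
\newblock The distribution of the logarithmic derivative of the Riemann zeta function.
\newblock {\em Proc. London Math. Soc. (3)}, 72:1--27, 1996.

\bibitem{Hejhal}
D.~A. Hejhal.
\newblock On the distribution of $\log |\zeta'(1/2+it)|$.
\newblock In {\em Number theory, trace formulas and discrete groups}, pages 343--370. Academic Press, 1989.

\bibitem{Hughes}
S.~D. Hughes.
\newblock Sharp tails for arguments of Dirichlet $L$-functions.
\newblock {\em Preprint}, arXiv:2611.29424, 2026.

\bibitem{Inoue}
S.~Inoue.
\newblock Exponential moments of the logarithm of the Riemann zeta-function twisted by arguments.
\newblock {\em Preprint}, 2022.

\bibitem{LEH}
P.~Le~Doussal, Y.~Etzioni and B.~Horovitz.
\newblock Winding of planar Gaussian processes.
\newblock {\em J. Stat. Mech.}, P07012, 2009.

\bibitem{Lester}
S.~J. Lester.
\newblock The distribution of the logarithmic derivative of the Riemann zeta-function.
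\newblock {\em Q. J. Math.}, 65:1319--1344, 2014.

\bibitem{LM}
N.~Levinson and H.~L. Montgomery.
\newblock Zeros of the derivatives of the Riemann zeta-function.
\newblock {\em Acta Math.}, 133:49--65, 1974.

\bibitem{Naj}
J.~Najnudel.
\newblock Exponential moments of the argument of the Riemann zeta function on the critical line.
\newblock {\em Preprint}, 2018.

\bibitem{PS}
R.~T. Powers and E.~St\o rmer.
\newblock Free states of the canonical anticommutation relations.
\newblock {\em Commun. Math. Phys.}, 16:1--33, 1970.

\bibitem{Rice}
S.~O. Rice.
\newblock Statistical properties of a sine wave plus random noise.
\newblock {\em Bell System Tech. J.}, 27:109--157, 1948.

\bibitem{SW}
E.~Saksman and C.~Webb.
\newblock The Riemann zeta function and Gaussian multiplicative chaos: statistics on the critical line.
\newblock {\em Ann. Probab.}, 48:2680--2754, 2020.

\bibitem{Selberg}
A.~Selberg.
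\newblock Contributions to the theory of the Riemann zeta-function.
\newblock {\em Arch. Math. Naturvid.}, 48(5):89--155, 1946.

\bibitem{Spira}
R.~Spira.
\newblock Another zero-free region for $\zeta^{(k)}(s)$.
\newblock {\em Proc. Amer. Math. Soc.}, 26:246--247, 1970.

\bibitem{Tit}
E.~C. Titchmarsh.
\newblock {\em The theory of the Riemann zeta-function}.
\newblock Oxford University Press, second edition, revised by D.~R. Heath-Brown, 1986.

\end{thebibliography}

\end{document}
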